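\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand\codim{\operatorname{codim}}
\newcommand\Ann{\operatorname{Ann}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\RHom{\operatorname{RHom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Proj{\operatorname{Proj}}
\newcommand\Coh{\operatorname{Coh}}
\newcommand\length{\operatorname{length}}
\newcommand\dv{\operatorname{div}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\CHb}{\overline{\mathrm{CH}}}

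\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}

\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fw}{{\mathfrak w}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}
\title{Liaison classes and algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
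We classify the even Gorenstein liaison classes of subschemes of codimension at least three on an arbitrary arithmetically Cohen-Macaulay variety $X$. A class is determined by its deficiency, which generalizes the Rao module, together with an element of a quotient $\Lambda$ of a Grothendieck group. The two invariants are independent. Rationally, $\Lambda$ is a sum of Chow groups of $X$ modulo the hyperplane class. For curves the second invariant is the canonical class. In particular, on a smooth complex hypersurface of dimension at least four, Rao modules determine the even liaison classes of curves if and only if the hypersurface is Fano. The proof combines a classification of Nagel's liaison classes of modules, valid in every positive codimension, with a construction that turns links of modules into links of ideals. We also settle Nagel's problem whether even liaison classes of modules are determined by stable equivalence classes: this is true over polynomial rings and false over the cone over a smooth quadric surface.
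\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec-intro}

Liaison divides the equidimensional subschemes of a projective scheme into classes, and the basic problem of the theory is to say what these classes are. For links by complete intersections in codimension two the answer is classical. The arithmetically Cohen-Macaulay subschemes of $\PP^n$ form one class \cite{PS}, two space curves are evenly linked exactly when their Rao modules agree up to shift \cite{Rao1}, and in general the even classes correspond to stable equivalence classes of reflexive modules \cite{Rao2}. This correspondence has been carried over from $\PP^n$ to other ambient varieties (cf.\ \cite{N1}, \cite{H2}).

In higher codimension it has proved more fruitful to link by arithmetically Gorenstein schemes \cite{Schenzel}, \cite{KMMNP}. The guiding questions are whether all arithmetically Cohen-Macaulay subschemes are glicci, that is, lie in the class of a complete intersection, and whether the Rao module determines the even class of a curve (cf.\ \cite{H1}, \cite{MN}). Both questions make sense on any ambient variety $X$, where one requires the linking schemes to lie on $X$. Casanellas, Drozd, and Hartshorne \cite{CDH} translated the case of codimension two on an arithmetically Gorenstein variety into a problem about maximal Cohen-Macaulay modules, and solved it for the smooth quadric threefold. Building on their method, Somasundaram \cite{Som} has recently shown that arithmetically Cohen-Macaulay subschemes of $\PP^n$ of dimension at most one are glicci, as are Cohen-Macaulay monomial ideals and $\fm$-primary ideals in Gorenstein rings of dimension at least two. He also shows that the glicci question has a negative answer over some singular Gorenstein rings. So on a general $X$ something besides cohomology must enter. No complete set of invariants has been known.

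Nagel \cite{N2} proposed to study Gorenstein liaison by embedding it into a liaison theory of modules, in which one links by self-dual modules. Over a Gorenstein ring he constructed maps $\Phi$ and $\Psi$ from the even classes of modules to stable equivalence classes. He singled out their injectivity as the main open problem, and he asked which classes contain a cyclic module.

In this paper we carry out this program and obtain complete invariants. The ingredient that was missing turns out to be an algebraic cycle. Let $X$ be an arithmetically Cohen-Macaulay variety over an infinite field, let $h$ be its hyperplane class, and consider unmixed subschemes $Y$ of dimension $d$ and codimension $c \geq 3$ on $X$. Our main result (Theorem \ref{thm-main}) is that there is a bijection
$$
\{\mbox{even Gorenstein liaison classes on } X\} \longrightarrow \cD \times \Lambda .
$$
The first component is the deficiency of $Y$, a truncated dualizing complex taken up to shift, and the set $\cD$ of its values is described explicitly. The group $\Lambda$ is the Grothendieck group of Cohen-Macaulay modules of codimension $c$ modulo the classes of symmetrically self-dual modules. We show (Theorem \ref{thm-chow}) that
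$$
\Lambda \otimes \QQ \; \cong \bigoplus_{i \geq 1 \text{ odd}} \CH_{d-i}(X)_{\QQ} \, / \, h \cdot \CH_{d-i+1}(X)_{\QQ}.
$$
For curves over an algebraically closed field we compute $\Lambda$ integrally. The outcome is the following form of Rao's theorem (Corollary \ref{cor-curves}): \emph{if $\dim X \geq 4$, then two curves are evenly Gorenstein linked on $X$ if and only if their Rao modules agree up to shift and their canonical classes agree in $\CH_0(X)/h \cdot \CH_1(X)$.} On a smooth complex hypersurface the second condition is empty in the Fano case. In all other cases each Rao module belongs to uncountably many even classes (Corollary \ref{cor-fano}).

The paper is organized as follows. Section \ref{sec-linking} recalls module linkage and introduces the group $\Lambda$. We work over a local or graded Cohen-Macaulay ring, and we treat at the same time the variant in which the linking modules must be perfect. In Section \ref{sec-action} we show that $\Lambda$ acts on the set of even classes by direct sums. Section \ref{sec-modules} identifies the orbits of this action, which classifies the even liaison classes of modules (Theorem \ref{thm-modules}).

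Section \ref{sec-ideals} contains the passage from modules to ideals. We realize every symmetric linking module of codimension at least three as a subquotient of a Gorenstein quotient of the given ring, in such a way that a whole chain of module links becomes a chain of links of ideals. It also follows that each class of codimension at least three contains a cyclic module. The classification of ideals is false in codimension two (Remark \ref{rem-codim2}). As is usual, links are algebraic: linked schemes may have common components.

The group $\Lambda$ is compared with Chow groups in Section \ref{sec-chow}. The final Section \ref{sec-perfect} returns to the maps $\Phi$ and $\Psi$. They are injective over a polynomial ring, because there $\Lambda$ vanishes (Theorem \ref{thm-regular}). Thus for $X = \PP^n$ the second invariant disappears and the two guiding questions have affirmative answers. Over $K[x,y,z,w]/(xy-zw)$, however, the perfect modules of codimension three fall into infinitely many classes, so the maps are not injective (Theorem \ref{thm-quadric}).

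\section{Linking modules} \label{sec-linking}

In this section we fix our conventions, restate module linkage in terms of pairings, and define the liaison group.

The ring $R$ is always a Cohen-Macaulay local ring with a canonical module or a standard graded Cohen-Macaulay algebra over an infinite field $K$. We write $\fm$ for its (homogeneous) maximal ideal and $\omega$ for its canonical module, whose grading matters only up to shift. The arguments are written for the graded case. There all modules, ideals, elements, and maps are homogeneous, and maps have degree zero unless we say otherwise. Deleting the degrees gives the local case. We fix an integer $c$ with $1 \leq c \leq \dim R$.

Let $(\EE^{\bullet}, \partial)$ be the minimal (graded) injective resolution of $\omega$. Thus $\EE^i$ is a direct sum of shifted injective hulls of modules $R/\fp$, where $\fp$ has height $i$. Put
$$
\HH := \ker (\EE^c \to \EE^{c+1}).
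$$
Apart from these, modules are finitely generated. For every module $N$ we have $\Ext^1_R(N, \HH) \cong \Ext_R^{c+1}(N, \omega)$. If $\codim M \geq c$, then $\Hom_R(M, \EE^{c-1}) = 0$, and so
$$
M^{\dagger} := \Ext^c_R(M, \omega) = \Hom_R(M, \HH).
$$
We call $M$ \emph{pure} if all its associated primes have height $c$. The zero module counts as pure. The module $M^{\dagger}$ is always pure. At a prime of height $c$ the functor $\dagger$ localizes to Matlis duality, and it is an exact duality on Cohen-Macaulay modules of codimension $c$ (cf.\ \cite{BH}, Sections 3.3 and 3.6).

Let $\cC$ be the class of Cohen-Macaulay modules of codimension $c$, together with $0$. If $R$ is Gorenstein, let $\cP \subset \cC$ be the subclass of modules of finite projective dimension. The letter $\cA$ stands for either $\cC$ or $\cP$. In both cases $\cA$ is closed under $\dagger$, shifts, extensions, and kernels of epimorphisms. It contains $R/\fq$ for every complete intersection $\fq$ of codimension $c$. Hence every module of codimension at least $c$ is a quotient of a module in $\cA$.

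\begin{definition} \label{def-linking}
A \emph{linking module of degree $s$} is a module $C \in \cA$ with a bilinear pairing $\langle \; , \, \rangle: C \times C \to \HH(-s)$ that induces an isomorphism $C \to C^{\dagger}(-s)$. It is \emph{symmetric} if the pairing is.

Modules $M, N$ are \emph{directly linked} by $C$, or \emph{linked in degree $s$}, if $M \cong C/U$ and $N \cong C/V$, where $U, V$ are \emph{orthogonal complements}, that is,
$$
V = \{b \in C \mid \langle U, b \rangle = 0\} \quad \mbox{and} \quad U = \{a \in C \mid \langle a, V \rangle = 0\}.
$$
\end{definition}

Transposing the pairing shows that this relation is symmetric. The pairing identifies $U$ with $N^{\dagger}(-s)$, so we have an exact sequence
\begin{equation} \label{eq-standard}
0 \to N^{\dagger} \to C^{\dagger} \to M(s) \to 0
\end{equation}
whose first map is the dual of $C \to N$. Since $M(s)$ embeds into $V^{\dagger}$, linked modules are pure. Conversely, if $C/U$ is pure and $V$ is defined by the first equation above, then the second one holds, as one checks at the primes of height $c$.

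\begin{example} \label{ex-linking}
(i) For $B \in \cA$ and $s \in \ZZ$, the module $B \oplus B^{\dagger}(-s)$ with the pairing $\langle (b, \varphi), (b', \varphi') \rangle = \varphi(b') + \varphi'(b)$ is a symmetric linking module of degree $s$ (cf.\ \cite{N2}, Example 2.5).

(ii) Let $R/G \in \cA$ be a Gorenstein ring. Then $0 :_{\HH} G = (R/G)^{\dagger}$ is generated by an element $F$ with annihilator $G$, and $\langle a, b \rangle = abF$ makes $R/G$ a symmetric linking module. Proper ideals $I, I'$ are \emph{G-linked} by $G$ if $G : I = I'$ and $G : I' = I$. This says that $I/G$ and $I'/G$ are orthogonal complements, so $R/I$ and $R/I'$ are then directly linked.
\end{example}

One may link by all linking modules or only by the symmetric ones. Until the end of Section \ref{sec-modules} we fix either of these two conventions. We write $M \sim N$ if $M$ and $N$ are \emph{evenly linked}, that is, joined by an even number of direct links.

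\begin{remark} \label{rem-comparison}
If $\cA = \cP$ and all linking modules are allowed, then they are the quasi-Gorenstein modules of \cite{N2}, and we obtain the module liaison defined there. If $R = K[x_0,\ldots,x_n]/I$ and $\cA = \cC$, we obtain the liaison relative to $I$ that is proposed at the end of Section 3 of \cite{N2}. G-linkage for $\cA = \cC$ is Gorenstein liaison on $\Proj R$ in the sense of \cite{CDH}. Unlike \cite{N2}, we admit the zero module. We will see in Remark \ref{rem-zero} that this makes no difference.
\end{remark}

\begin{definition} \label{def-group}
The \emph{liaison group} $\Lambda$ is the quotient of the Grothendieck group $K_0(\cA)$, formed with respect to short exact sequences, by the subgroup generated by the allowed linking modules. When the choices have to be named, we write $\Lambda(\cA)$ if only symmetric linking modules are allowed, and $\Lambda'(\cA)$ if all are.
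\end{definition}

By Example \ref{ex-linking}(i) we have $[A] = -[A^{\dagger}(-s)]$ in $\Lambda$ for all $s$. Hence $[A(j)] = [A]$, and every element of $\Lambda$ is the class of a module in $\cA$.

Let $\widehat{\cC}$ be the class of all modules of codimension at least $c$, and let $\widehat{\cP}$ consist of those of finite projective dimension. A module $M \in \widehat{\cA}$ has a finite resolution by modules in $\cA$: truncate a free resolution over $R/\fq$, where $\fq \subset \Ann M$ is a complete intersection of codimension $c$. The resolution theorem (\cite{Quillen}, \S 4) gives $K_0(\cA) \cong K_0(\widehat{\cA})$. So each $M \in \widehat{\cA}$ has a class $[M] \in \Lambda$, which is additive on exact sequences and invariant under shifts.

\section{The action of the liaison group} \label{sec-action}

The aim of this section is to express even linkage in terms of extensions by modules in $\cA$. We start with a supply of links.

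\begin{lemma} \label{lem-links}
\begin{itemize}
\item[(a)] If $M, N$ as well as $M', N'$ are linked in degree $s$, then so are $M \oplus M'$ and $N \oplus N'$.
\item[(b)] Let $0 \to Z \to B \to M \to 0$ be exact, where $M$ is pure and $B \in \cA$. Let $T$ be the image of $B^{\dagger} \to Z^{\dagger}$. Then, for every $s$, the module $M$ is linked in degree $s$ to $B \oplus T(-s)$.
\item[(c)] Each $A \in \cA$ is linked to itself in every degree.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) take the orthogonal sum of the linking modules. For (b) note that $Z \oplus B^{\dagger}(-s)$ and $0 \oplus M^{\dagger}(-s)$ are orthogonal complements in $B \oplus B^{\dagger}(-s)$. Claim (c) is the case $Z = 0$.
\end{proof}

The next two results extend Lemmas 3.11 and 3.14 of \cite{N2}.

\begin{proposition} \label{prop-action}
The rule $[A] \cdot M := M \oplus A$ defines an action of $\Lambda$ on the set of even liaison classes of pure modules.
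\end{proposition}

\begin{proof}
By Lemma \ref{lem-links}(a) and (c), we may add $A \in \cA$ to every member of a chain of links. So the monoid $(\cA, \oplus)$ acts on the even classes.

Let $C$ be a linking module of degree $s$. It links $C$ to $0$. Choose a module $N$ that is linked to $M$ in degree $s$. Then $N$ is also linked to $M \oplus C$, and thus $C$ acts trivially. In particular, each $A \in \cA$ acts bijectively, with inverse $A^{\dagger}$.

Now let $0 \to A' \to B \to A \to 0$ be exact in $\cA$. By Lemma \ref{lem-links}, $A$ is linked in degree $0$ both to $A$ and to $B \oplus A'^{\dagger}$. If $N$ is linked to $M$ in degree $0$, it follows that $N \oplus A$ is linked both to $M \oplus A$ and to $M \oplus B \oplus A'^{\dagger}$. Hence $B$ acts in the same way as $A \oplus A'$.
\end{proof}

\begin{remark} \label{rem-zero}
A chain of links between non-zero modules $M, N$ can be replaced by one of the same parity that avoids the zero module. Add a linking module $C \neq 0$ to all its members, and join $M$ to $M \oplus C$ and $N$ to $N \oplus C$ as in the proof above.
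\end{remark}

Let us call a monomorphism of pure modules \emph{admissible} if its cokernel is in $\cA$.

\begin{proposition} \label{prop-admissible}
Let $M$ be a pure module.
\begin{itemize}
\item[(a)] $M \sim M(j)$ for every integer $j$.
\item[(b)] If $M \to P$ is admissible with cokernel $A$, then $P \sim M \oplus A$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) In the notation of Lemma \ref{lem-links}(b), $M$ is linked to $B \oplus T$, and $M(j)$ is linked in degree $-j$ to $B(j) \oplus T$. These two modules are evenly linked because $[B] = [B(j)]$.

(b) Choose an epimorphism $B' \to P$ with $B' \in \cA$. Let $Z$ be its kernel and let $B$ be the preimage of $M$. As $B'/B \cong A$, the module $B$ is in $\cA$ and $B'^{\dagger} \to B^{\dagger}$ is surjective. So $B'^{\dagger}$ and $B^{\dagger}$ have the same image $T$ in $Z^{\dagger}$. By Lemma \ref{lem-links}, $P$ is linked to $B' \oplus T$ and $M \oplus A$ is linked to $B \oplus A \oplus T$. We conclude by Proposition \ref{prop-action} since $[B'] = [B \oplus A]$.
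\end{proof}

This leads to a description of even linkage that does not mention links.

\begin{theorem} \label{thm-criterion}
Pure modules $M, N$ are evenly linked if and only if there are an integer $j$ and admissible monomorphisms $M \to P \leftarrow N(j)$ whose cokernels have the same class in $\Lambda$.
\end{theorem}

\begin{proof}
If such maps exist and have cokernels $A, A'$, then $M \oplus A \sim P \sim N \oplus A'$ by Proposition \ref{prop-admissible}. Acting by $-[A] = -[A']$ gives $M \sim N$.

For the converse we first note that the condition is transitive. Given admissible monomorphisms $M \to P \leftarrow N$ and $N \to P' \leftarrow L$, let $P''$ be the pushout of $P$ and $P'$ over $N$. Then $M \to P'' \leftarrow L$ are admissible, and their cokernels have the classes $[P/M] + [P'/N]$ and $[P/N] + [P'/L]$.

So it is enough to consider modules $M_1, M_2$ that are directly linked to one module $N$, say by $C_1$ and $C_2$. Choose $B \in \cA$ with an epimorphism onto the fibre product $C_1 \times_N C_2$. The maps $B \to C_i$ are surjective, with kernels $A_i \in \cA$, and they induce the same map $B \to N$. Put $P := B^{\dagger}/N^{\dagger}$. By \eqref{eq-standard}, its submodule $C_i^{\dagger}/N^{\dagger}$ is a shift of $M_i$. The quotient is $A_i^{\dagger}$, whose class $-[A_i] = -[B]$ does not depend on $i$.
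\end{proof}

\section{Even liaison classes of modules} \label{sec-modules}

In this section we determine the orbits of $\Lambda$. We work in the bounded derived category of finitely generated (graded) $R$-modules. By the codimension of a complex we mean that of its total cohomology.

\begin{definition} \label{def-deficiency}
For a pure module $M$ put $D(M) := \tau_{> c} \RHom_R(M, \omega)$. Pure modules $M, N$ have \emph{the same deficiency} if, for some integer $j$,
\begin{itemize}
\item[(i)] in case $\cA = \cC$: the complexes $D(M)$ and $D(N(j))$ are isomorphic;
\item[(ii)] in case $\cA = \cP$: the $c$-th syzygy modules of $M$ and $N(j)$ are isomorphic up to free summands.
\end{itemize}
\end{definition}

The truncated dualizing complex was introduced into liaison theory by Schenzel \cite{Schenzel}. Its cohomology modules are dual to the modules $H^i_{\fm}(M)$ with $i < \dim M$. Condition (ii) says that $\Phi(M) = \Phi(N)$, where $\Phi$ is the map of \cite{N2}, Theorem 5.7.

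Let $\cN$ be the class of complexes $Q$ of codimension at least $c$ such that $\Ext^i_R(Q, \omega) = 0$ for all $i > c$. If $\cA = \cP$, we require in addition that $Q$ be a perfect complex. The class $\cN$ is closed under extensions, and it contains $B[-j]$ for all $B \in \cA$ and $j \geq 0$. Part (b) of the next lemma uses a familiar way of killing cohomology (cf.\ \cite{RS}).

\begin{lemma} \label{lem-killing}
Let $Q$ be a complex of codimension at least $c$.
\begin{itemize}
\item[(a)] If $Q \in \cN$, then $H^i(Q) = 0$ for $i < 0$. If also $H^i(Q) = 0$ for $i > 0$, then $Q$ is isomorphic to a module in $\cA$.
\item[(b)] If $H^i(Q) = 0$ for $i < 0$, then there is a morphism from $Q$ to a module whose cone is an iterated extension of complexes $B[-j]$ with $B \in \cA$ and $j \geq 0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The cohomology modules of $Q' = \RHom_R(Q, \omega)$ lie in degrees at most $c$, and $\Ext^p_R(-, \omega)$ vanishes on them for $p < c$. Since $Q \cong \RHom_R(Q', \omega)$, the first claim follows. The second is the usual characterization of Cohen-Macaulay modules.

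(b) Let $j$ be maximal with $H^j(Q) \neq 0$, and assume $j > 0$. Choose a regular sequence $f_1,\ldots,f_c$ that annihilates the cohomology of $Q$. Every morphism to $Q$ is killed by a power of each $f_i$. An element of $H^j(Q)$ is a morphism $R(a)[-j] \to Q$. Treating $f_1,\ldots,f_c$ in turn, we see that it factors through $(R/(f_1^{n_1},\ldots,f_c^{n_c}))(a)[-j]$ for suitable exponents. So there is a morphism $B[-j] \to Q$ with $B \in \cA$ that is surjective on $H^j$. Its cone $Q_1$ has cohomology only in the degrees $0,\ldots,j-1$, and the cone of $Q \to Q_1$ is $B[1-j]$. Induction on $j$ and the octahedral axiom complete the proof.
\end{proof}

\begin{proposition} \label{prop-deficiency}
Pure modules $M, N$ have the same deficiency if and only if there are admissible monomorphisms $M \to P \leftarrow N(j)$ for some integer $j$.
\end{proposition}

\begin{proof}
An admissible monomorphism $M \to P$ induces isomorphisms on $\Ext^i_R(-, \omega)$ for $i > c$, hence an isomorphism $D(P) \to D(M)$. If its cokernel is perfect, then the horseshoe lemma shows that the $c$-th syzygies of $M$ and $P$ agree up to free summands. This proves one implication.

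Conversely, suppose that $M, N$ have the same deficiency. We may assume $j = 0$. It suffices to find morphisms $M \to Q \leftarrow N$ to a complex $Q$ with both cones in $\cN$. Indeed, $Q$ then has no cohomology in negative degrees, so Lemma \ref{lem-killing}(b) gives a morphism $Q \to P$ to a module with cone in $\cN$. The cones of $M \to P$ and $N \to P$ lie in $\cN$ and have no cohomology in positive degrees. By Lemma \ref{lem-killing}(a), both maps are injective with cokernel in $\cA$.

\emph{Case 1: $\cA = \cC$.} Put $Z := \RHom_R(D(M), \omega) \cong \RHom_R(D(N), \omega)$. Dualizing the triangle $M^{\dagger}[-c] \to \RHom_R(M, \omega) \to D(M)$ we get a triangle
$$
Z \to M \to \RHom_R(M^{\dagger}, \omega)[c],
$$
whose last term is in $\cN$ by biduality. The same holds for $N$. So we can take for $Q$ the homotopy pushout of $M \leftarrow Z \to N$.

\emph{Case 2: $\cA = \cP$.} Choose free resolutions of $M$ and $N$ with the same $c$-th syzygy module $E$. They give triangles
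$$
T_M \to M \to E[c] \to T_M[1], \qquad T_N \to N \to E[c] \to T_N[1],
$$
where $T_M, T_N$ are complexes of free modules in the homological degrees $0,\ldots,c-1$. Let $\fq \subset \Ann M$ be a complete intersection of codimension $c$, and put $V := \RHom_R(R/\fq, T_N)$. Using the Koszul complex, we see that $V$ is a finite free complex in homological degrees at most $c-1$. Its codimension is at least $c$, so $V[1] \in \cN$.

Let $W$ be the cone of the natural morphism $V \to T_N$, and let $Q$ be the cone of the composition $V \to T_N \to N$. Then $N \to Q$ has the cone $V[1]$, and the octahedral axiom yields a triangle
$$
W \to Q \to E[c] \to W[1]
$$
whose last map is the composition $E[c] \to T_N[1] \to W[1]$. Since $M$ is an $R/\fq$-module, by adjunction every morphism $M \to T_N[1]$ factors through $V[1]$. Hence the composition $M \to E[c] \to W[1]$ is zero, and $M \to E[c]$ lifts to a morphism $M \to Q$. Its cone has codimension at least $c$, and it is an extension of $T_M[1]$ by $W$. These are finite free complexes in homological degrees at most $c$. Thus the cone lies in $\cN$.
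\end{proof}

Let $\cD$ be the set of isomorphism classes, up to degree shift, of complexes $D$ that satisfy
$$
H^i(D) = 0 \;\; \mbox{for } i \leq c \qquad \mbox{and} \qquad \codim H^i(D) > i \;\; \mbox{for } i > c,
$$
where the zero module has infinite codimension. By local duality, a module $M$ of codimension at least $c$ is pure if and only if $\tau_{>c} \RHom_R(M, \omega)$ is such a complex. We can now classify the even classes of modules.

\begin{theorem} \label{thm-modules}
\begin{itemize}
\item[(a)] Two even liaison classes lie in the same orbit of $\Lambda$ if and only if their members have the same deficiency.
\item[(b)] Pure modules $M, N \in \widehat{\cA}$ are evenly linked if and only if they have the same deficiency and $[M] = [N]$ in $\Lambda$. In particular, the even classes of modules in $\cA$ form a group under direct sum, and this group is $\Lambda$.
\item[(c)] If $\cA = \cC$, then $M \mapsto (D(M), [M])$ is a bijection from the set of even liaison classes of pure modules onto $\cD \times \Lambda$.
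\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{thm-criterion} and Proposition \ref{prop-deficiency}, the deficiency is constant on even classes, and it does not change when we add a module in $\cA$. Conversely, let $M, N$ have the same deficiency. Choose admissible monomorphisms $M \to P \leftarrow N(j)$, with cokernels $A, A'$. Then $M \oplus A \sim N \oplus A'$ by Proposition \ref{prop-admissible}, proving (a). If $M, N \in \widehat{\cA}$, then $[M] - [N] = [A'] - [A]$ for every such pair of maps. So (b) follows from Theorem \ref{thm-criterion}.

In (c) only the surjectivity is left. Let $D \in \cD$. The complex $Z = \RHom_R(D, \omega)$ has codimension at least $c$ and cohomology only in positive degrees. Lemma \ref{lem-killing}(b) provides a morphism from $Z$ to a module $M$ with cone in $\cN$. Dualizing it gives $\tau_{>c} \RHom_R(M, \omega) \cong D$. Hence $M$ is pure and $D(M) \cong D$. Adding a suitable module in $\cC$ we reach any prescribed class in $\Lambda$.
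\end{proof}

Modules in $\cA$ are linked to themselves. So for them there is no difference between liaison classes and even liaison classes.

\begin{corollary} \label{cor-injective}
Let $R$ be Gorenstein. In codimension $c$, the fibres of the map $\Phi$ are the orbits of $\Lambda'(\cP)$. The maps $\Phi$ and $\Psi$ are injective in codimension $c$ if and only if $\Lambda'(\cP) = 0$.
\end{corollary}

\begin{proof}
For $\Phi$ this follows from Theorem \ref{thm-modules}(a) and (b). The map $\Psi$ differs from $\Phi$ by the bijections induced by linking and by dualizing (\cite{N2}, Remark 5.9).
\end{proof}

\section{From modules to ideals} \label{sec-ideals}

In this section only symmetric linking modules are allowed. Its goal is the main result of the paper.

\begin{theorem} \label{thm-main}
Assume that $R$ is generically Gorenstein and that $c \geq 3$. Then $I \mapsto R/I$ induces a bijection from the set of even G-liaison classes of unmixed ideals of codimension $c$ onto the set of even liaison classes of pure modules. This holds for $\cA = \cC$ and, if $R$ is Gorenstein, for $\cA = \cP$.

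In particular, if all ideals with Gorenstein quotient may be used for linking, then
$$
I \mapsto (D(R/I), [R/I])
$$
is a bijection from the set of even G-liaison classes onto $\cD \times \Lambda(\cC)$.
\end{theorem}

The proof needs some preparation. The first lemma collects facts about twisted anticanonical divisors and basic double links, which go back to \cite{LR} and \cite{KMMNP}. We include the argument because we have to know the degrees.

\begin{lemma} \label{lem-divisors}
Let $R/\fs$ be Cohen-Macaulay of codimension $c-1$, and let $\fw$ be an ideal with $(\fw + \fs)/\fs \cong \Ext^{c-1}_R(R/\fs, \omega)(-\delta)$. Let $g, g' \in \fm$ be regular modulo $\fs$.
\begin{itemize}
\item[(a)] The ring $R/(\fs + g \fw)$ is Gorenstein of codimension $c$, and $0 :_{\HH} (\fs + g\fw)$ is generated in degree $-\delta - \deg g$.
\item[(b)] The ideals $\fs + (g)$ and $\fs + g' \fw$ are G-linked by $\fs + g g' \fw$, and $[R/(\fs + (g))] = 0$ in $\Lambda$.
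\item[(c)] If $I \supset \fs$ is unmixed of codimension $c$, then so is $\fs + gI$, and the two ideals are G-linked in two steps.
\end{itemize}
Here, if $\cA = \cP$, we assume that $\fs$ is perfect.
\end{lemma}

\begin{proof}
Write $\omega' = \Ext^{c-1}_R(R/\fs, \omega)$. This module is faithful over $R/\fs$, so $\fs + g\fw$ has codimension at least $c$. The exact sequence
$$
0 \to \omega'(-\delta - \deg g) \to R/\fs \to R/(\fs + g\fw) \to 0
$$
shows that its last term is in $\cA$. Dualizing it, we get an epimorphism from $(R/\fs)(\delta + \deg g)$ onto $(R/(\fs + g\fw))^{\dagger}$. This proves (a).

Modulo $\fs$ we have $gg'\fw : g = g'\fw$, and $gg'\fw : g'\fw = (g)$ because $\Hom(\omega', \omega') = R/\fs$. Moreover, $R/(\fs + (g))$ is the cokernel of the monomorphism from a shift of $R/(\fs + g'\fw)$ to $R/(\fs + gg'\fw)$ given by $g$. Claim (b) follows.

For (c), note that $R/(\fs + gI)$ is an extension of $R/(\fs + (g))$ by a shift of $R/I$, hence pure. Take $g' \in \fm I$, and put $G = \fs + g'\fw$ and $G' = \fs + gg'\fw$. Multiplication by $g$ maps $I/G$ isomorphically onto $(\fs + gI)/G'$. Thus $G : I = G' : (\fs + gI)$, and this proper ideal is G-linked to both ideals.
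\end{proof}

The next lemma recognizes Gorenstein rings with a prescribed subquotient. It describes them by a dual generator, as in Macaulay's theory of inverse systems.

\begin{lemma} \label{lem-gluing}
Let $R/J$ and $R/J'$ be Cohen-Macaulay of codimension $c$, let $C$ be a linking module, and let $\rho: J \to C$, $\rho': J' \to C$ be epimorphisms of any degree. Assume that $F \in \HH$ satisfies
\begin{itemize}
\item[(i)] $abF = \langle \rho a, \rho' b \rangle$ for all $a \in J$, $b \in J'$;
\item[(ii)] $(\ker \rho) F = 0 :_{\HH} J'$ and $(\ker \rho') F = 0 :_{\HH} J$.
\end{itemize}
Put $G := \Ann F$. Then $R/G$ is Gorenstein, and it has a filtration whose quotients are shifts of $(R/J')^{\dagger}$, $C$, and $R/J$. If $U, V \subset C$ are orthogonal complements, then $\rho^{-1}(U)$ and $\rho'^{-1}(V)$ are G-linked by $G$.
\end{lemma}

\begin{proof}
The annihilator of $0 :_{\HH} J' = (R/J')^{\dagger}$ is $J'$. So (ii) gives $G : \ker \rho = J'$, and likewise $G : \ker \rho' = J$. In particular $G \subset J \cap J'$, and then $G \subset \ker \rho$ by (i). The chain $G \subset \ker \rho \subset J \subset R$ gives the filtration. Hence $R/G$ is Cohen-Macaulay of codimension $c$.

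We claim that its canonical module $0 :_{\HH} G$ is generated by $F$. Let $F' \in 0 :_{\HH} G$. The rule $aF \mapsto aF'$, for $a \in \ker \rho$, defines a map $(R/J')^{\dagger} \to \HH$. By biduality it is multiplication by some $b_0 \in R$. So $F' - b_0F$ is killed by $\ker \rho$, and $a \mapsto a(F' - b_0F)$ induces a map $J/\ker \rho \to \HH$. As the pairing on $C$ is perfect, this map equals $a \mapsto \langle \rho a, \rho' b \rangle = abF$ for some $b \in J'$. Now $F' - b_0F - bF$ is killed by $J$, hence lies in $RF$ by (ii). Thus $R/G$ is Gorenstein.

Finally, $G : \rho^{-1}(U)$ is contained in $G : \ker \rho = J'$. By (i) it consists of those $b \in J'$ for which $\langle U, \rho' b \rangle = 0$, so it is $\rho'^{-1}(V)$. The other equality is proved in the same way.
\end{proof}

To apply this lemma we need ideals that map onto arbitrary modules, and whose products detect arbitrary symmetric pairings. Since $R$ is generically Gorenstein, we can identify $\omega$ with a proper ideal $\fk$ such that $R/\fk$ is Cohen-Macaulay of codimension one (\cite{BH}, Proposition 3.3.18). In the following construction and in the two lemmas after it we assume $c = 3$.

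\begin{construction} \label{constr}
Let $\fq$ be a complete intersection of codimension $3$, and let $L$ be a free module with basis $e_1,\ldots,e_r$, where $r \geq 2$. We choose elements $x_0,\ldots,x_r,y_0,\ldots,y_r,v$ of $\fq$ one at a time. At each stage, call a prime \emph{critical} if it has height at most two and is minimal over an ideal $\fb$ or $\fb + \fk$, where $\fb$ is generated by a (possibly empty) subset of the elements chosen so far. There are finitely many critical primes, and none contains $\fq$. Since $K$ is infinite, $\fq$ contains forms outside these primes in every degree exceeding the degrees of its generators.

First, choose $x_1,\ldots,x_r,y_0,\ldots,y_{r-1}$, each outside the critical primes, such that
$$
\deg x_k - \deg y_k = \deg e_{k+1} - \deg e_k \qquad (1 \leq k < r).
$$
Second, put $\fs' := \bigcap_{j < i} (x_i, y_j)$. Choose $v \in \fs'$ outside all critical primes that do not contain $\fs'$, and set $w := v^3$. Last, choose $x_0$ and $y_r$ outside the critical primes, both of the same degree $t$. It will be important that $t$ can be taken arbitrarily large after $w$ has been fixed. These choices guarantee:
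\begin{equation} \label{eq-general}
\parbox{0.8\textwidth}{Any three of the ideals $\fk, (v), (x_0),\ldots,(x_r), (y_0),\ldots,(y_r)$ generate an ideal of codimension at least $3$, except for the triples $(v), (x_i), (y_j)$ with $j < i$.}
\end{equation}

Define
$$
u_k := x_0 \cdots x_{k-1} \, y_k \cdots y_r \quad (0 \leq k \leq r+1), \qquad \fs := (u_0,\ldots,u_{r+1}).
$$
Up to sign, the $u_k$ are the maximal minors of the matrix of the relations $x_k u_k = y_k u_{k+1}$. The ideal $\fc := (u_0, u_{r+1})$ is a complete intersection. By the Hilbert-Burch theorem, $\fs$ is perfect of codimension two, and these relations give a free resolution $0 \to P_1 \to P_0 \to \fs \to 0$.

A minimal prime $\fp$ of $\fc$ contains exactly one $x_i$ and one $y_j$, and $\fc_{\fp} = (x_i, y_j)_{\fp}$. We have $u_k \notin \fp$ if and only if $j < k \leq i$. Hence $\fs_{\fp} = \fc_{\fp}$ if $i \leq j$, and $\fs_{\fp} = R_{\fp}$ otherwise. It follows that
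$$
\fs = \bigcap_{i \leq j} (x_i, y_j), \qquad \fc = \fs \cap \fs', \qquad \fc : \fs = \fs',
$$
and that $v$ is regular modulo $\fs$. With $\delta := \deg u_0 + \deg u_{r+1}$ we get
\begin{equation} \label{eq-ext}
\Ext^2_R(R/\fs, R)(-\delta) \cong \fs'/\fc \cong (\fs' + \fs)/\fs .
\end{equation}
Put $\fw := \fk \fs'$. Tensoring \eqref{eq-ext} with $\fk$ and multiplying gives an epimorphism from $\Ext^2_R(R/\fs, \omega)(-\delta)$ onto $(\fw + \fs)/\fs$. It is bijective at the minimal primes of $\fs$, which do not contain $\fk$, and its source has no other associated primes. So it is an isomorphism, and Lemma \ref{lem-divisors} applies to $\fs$, $\fw$, and $\delta$.

The matrix $P_1 \to P_0$ has entries in $\fq$, and $\fs \cap (w) = w\fs \subset \fq \fs$. Therefore we have an epimorphism
$$
\pi: \fs + (w) \to L/\fq L, \qquad u_k \mapsto e_k \;\; (1 \leq k \leq r), \qquad u_0, u_{r+1}, w \mapsto 0 .
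$$
It lowers degrees by the number $m := \deg u_k - \deg e_k$, which is the same for $k = 1,\ldots,r$. Each of $u_1,\ldots,u_r$ has both factors $x_0$ and $y_r$, whereas $u_0$ and $u_{r+1}$ have only one. Hence
\begin{equation} \label{eq-room}
2m - \delta - 2t \;\; \mbox{does not depend on } t.
\end{equation}
Finally, choose a linear form $\ell$ that is regular modulo $\fs$ and modulo all the ideals $\fk + (x_i)$ and $\fk + (y_j)$. In the local case put $\ell := 1$.
\end{construction}

The next lemma is the key step. It uses that $\Sym^2 \fs = \fs^2$, a known property of perfect ideals of codimension two that are generically complete intersections (cf.\ \cite{SV}).

\begin{lemma} \label{lem-form}
For each symmetric bilinear form $\beta$ on $L/\fq L$ with values in $\HH(-s)$ there is an element $F_1 \in \HH$ of degree $-2m-s$ such that $wF_1 = 0$ and
$$
abF_1 = \beta(\pi a, \pi b) \quad \mbox{for all } a, b \in \fs + (w).
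$$
\end{lemma}

\begin{proof}
Consider the complex
$$
0 \to \textstyle\bigwedge^2 P_1 \to P_1 \otimes P_0 \to \Sym^2 P_0 \to R .
$$
Its first three terms form the degree two part of the Koszul complex over $\Sym P_0$ on the linear forms given by $P_1$. At a prime of height at most two, $\fs$ is the unit ideal or a complete intersection. There these linear forms are a regular sequence that defines the Rees algebra, so the complex resolves $R/\fs^2$. By the acyclicity lemma it is a resolution of $R/\fs^2$ over $R$. Consequently,
$$
\Sym^2 \fs \cong \fs^2, \qquad \Ext^4_R(R/\fs^2, \omega) = 0,
$$
and
$$
\Ext^3_R(R/\fs^2, \omega) \cong \left( \textstyle\bigwedge^2 \Ext^2_R(R/\fs, R) \right) \otimes \omega .
$$
By \eqref{eq-ext}, a shift of $\Ext^2_R(R/\fs, R)$ is an ideal of $R/\fs$ that contains $v$. For elements $a, b$ of this ideal we have $v^2 (a \wedge b) = ab \, (v \wedge v) = 0$. So $v^2$ annihilates $\Ext^3_R(R/\fs^2, \omega)$.

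Since $\beta$ is symmetric, $ab \mapsto \beta(\pi a, \pi b)$ defines a map $\fs^2 \to \HH$ of degree $-2m-s$. It extends to $R$ because $\Ext^1_R(R/\fs^2, \HH) \cong \Ext^4_R(R/\fs^2, \omega) = 0$. Thus it is multiplication by some $F' \in \HH$. As $v \in \fq$, the element $vF'$ is killed by $\fs^2$. So it is a $3$-cocycle of $\Hom_R(R/\fs^2, \EE^{\bullet})$, and $wF' = v^2 \cdot vF'$ is a coboundary. Now $w$ lies in no prime of height two containing $\fs$, so it acts bijectively on $\Hom_R(R/\fs^2, \EE^2)$. Hence $wF' = w \, \partial z$ for some $z \in \EE^2$ with $\fs^2 z = 0$. The element $F_1 := F' - \partial z$ has the required properties.
\end{proof}

The following lemma will take care of the two ends of a chain.

\begin{lemma} \label{lem-ends}
Let $I \supset \fq$ be an unmixed ideal of codimension $3$, let $1 \leq k \leq r$, and let $g$ be the product of $w$ and a power of $\ell$. Then $I$ is evenly G-linked to
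$$
u_k I + (u_i \mid i \neq k) + (g).
$$
\end{lemma}

\begin{proof}
For $0 \leq j \leq k \leq l \leq r+1$, let $I_{j,l}$ be the ideal generated by $g$, by the products $x_j \cdots x_{i-1} y_i \cdots y_{l-1}$ with $j \leq i \leq l$ and $i \neq k$, and by $x_j \cdots x_{k-1} y_k \cdots y_{l-1} I$. Then $I_{k,k} = I$, and $I_{0,r+1}$ is the ideal in the statement. We have
$$
I_{j,l+1} = (g, x_j \cdots x_l) + y_l I_{j,l}, \qquad I_{j-1,l} = (g, y_{j-1} \cdots y_{l-1}) + x_{j-1} I_{j,l}.
$$
Let $\fb$ be the first summand in either formula. It is contained in $I_{j,l}$ since $\fq \subset I$. By \eqref{eq-general} and the choice of $\ell$, the ideal $\fb$ is a complete intersection, the element $y_l$, respectively $x_{j-1}$, is regular modulo $\fb$, and $\fb + \fk$ has codimension $3$. The last property implies that $(\fk + \fb)/\fb \cong \fk/\fb\fk$ is a canonical module of $R/\fb$. So Lemma \ref{lem-divisors}(c) applies to each step.
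\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The map is well defined by Example \ref{ex-linking}(ii). The last assertion follows from the first and Theorem \ref{thm-modules}(c). We proceed in four steps.

(I) \emph{Reduction to $c = 3$.} Given finitely many pure modules, choose $f_1,\ldots,f_{c-3}$ in the intersection of their annihilators such that they form a regular sequence on $R$ and on $R/\fk$. The ring $S := R/(f_1,\ldots,f_{c-3})$ is Cohen-Macaulay with the canonical ideal $\fk S$, and the modules have codimension $3$ over $S$. A pairing on one of them takes its values in the canonical module of $R/\fq$, where $\fq \supset (f_1,\ldots,f_{c-3})$ is a complete intersection of codimension $c$ annihilating the module. So symmetric linking modules over $R$ remain such over $S$, up to a change of degree. G-links in $S$ are G-links in $R$. Thus, whenever we use Construction \ref{constr} below, we do so over $S$.

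This also respects the case $\cA = \cP$. The ideals supplied by Lemma \ref{lem-divisors} will be perfect over $S$, hence over $R$. The remaining linking ideals will come from Lemma \ref{lem-gluing}, applied to the Cohen-Macaulay modules over $S$. The filtration given there shows that they are perfect over $R$ if $C$ is.

(II) \emph{Surjectivity.} Let $M$ be pure. Choose $\fq \subset \Ann M$ and an epimorphism $L \to M$. Put $J := \fs + (w)$, and let $\fa$ be the kernel of $J \to L/\fq L \to M$. We have an exact sequence
$$
0 \to M(-m) \to R/\fa \to R/J \to 0,
$$
and $[R/J] = 0$ by Lemma \ref{lem-divisors}(b). So $\fa$ is unmixed, and $R/\fa \sim M$ by Propositions \ref{prop-action} and \ref{prop-admissible}.

(III) \emph{A free module covering a chain.} To prove injectivity, let $R/I = M_0, M_1, \ldots, M_n = R/I'$ be a chain of links with $n$ even. So we have symmetric linking modules $C_i$, of degree $s_i$, and epimorphisms $\varphi_i: C_i \to M_{i-1}$ and $\psi_i: C_i \to M_i$ whose kernels are orthogonal complements. The module
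$$
\Gamma := \{(z_1,\ldots,z_n) \in C_1 \oplus \cdots \oplus C_n \mid \psi_i z_i = \varphi_{i+1} z_{i+1} \mbox{ for all } i < n\}
$$
maps onto each $C_i$. We claim that we may assume that
$$
\Gamma \to R/I \oplus R/I', \qquad (z_1,\ldots,z_n) \mapsto (\varphi_1 z_1, \psi_n z_n),
$$
is surjective. It is enough to have $(1,0)$ in the image. To achieve this we insert two links at the beginning of the chain. Let $B$ be the sum of two copies of a complete intersection quotient of $R$ of codimension $c$ that maps onto $R/I$. Map its generators $b, b'$ to $1, 0 \in R/I$. As in Lemma \ref{lem-links}(b), the module $C_1 := B \oplus B^{\dagger}$ links $R/I$ to $M_1 := B \oplus T$ by means of maps $\varphi_1, \psi_1$. Put $C_2 := C_1$, $M_2 := R/I$, $\psi_2 := \varphi_1$, and $\varphi_2 := \sigma \psi_1$, where the automorphism $\sigma$ of $B \oplus T$ interchanges $b$ and $b'$. Then $(b, b', 0, \ldots, 0)$ lies in $\Gamma$ and maps to $(1,0)$.

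Hence there is an epimorphism $L \to \Gamma$ from a free module such that $e_1$ and $e_2$ map to $(1,0)$ and $(0,1)$ in $R/I \oplus R/I'$, while $e_3,\ldots,e_r$ map to zero there. Choose $\fq$ such that it annihilates all the $C_i$, and carry out Construction \ref{constr}. Composing with $\pi$ gives maps $\rho_i: \fs + (w) \to C_i$ that are surjective on $\fs$, vanish on $(w)$, and satisfy $\psi_i \rho_i = \varphi_{i+1} \rho_{i+1}$. Denote the resulting map to $M_i$ by $\mu_i$, for $0 \leq i \leq n$.

(IV) \emph{The chain of ideals.} Define integers $\gamma_i$ by
$$
\gamma_0 := t, \qquad \gamma_{i-1} + \gamma_i = 2m - \delta + s_i .
$$
By \eqref{eq-room}, the differences $\gamma_i - t$ do not depend on $t$. So we can take $t$ so large that $\gamma_i \geq \deg w$ for all $i$. Let $g_i$ be the product of $w$ and a power of $\ell$ that has degree $\gamma_i$. (In the local case $g_i = w$.) Put
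$$
J_i := \begin{cases} \fs + (g_i) & \mbox{if $i$ is even,} \\ \fs + g_i \fw & \mbox{if $i$ is odd,} \end{cases} \qquad \fa_i := J_i \cap \ker \mu_i .
$$
We show that $\fa_{i-1}$ and $\fa_i$ are G-linked.

By Lemma \ref{lem-divisors}, the ideals $J_{i-1}$ and $J_i$ are G-linked by $G_0 := \fs + g_{i-1} g_i \fw$. Moreover, $0 :_{\HH} G_0$ has a generator $F_0$ of degree $-\delta - \gamma_{i-1} - \gamma_i = -2m - s_i$. Thus
$$
\fs F_0 = 0, \qquad J_{i-1} F_0 = 0 :_{\HH} J_i, \qquad J_i F_0 = 0 :_{\HH} J_{i-1}.
$$
Let $F_1$ be the element that Lemma \ref{lem-form} provides for the pull-back of the pairing of $C_i$. It has the same degree as $F_0$. We verify the hypotheses of Lemma \ref{lem-gluing} for
$$
F := F_0 + F_1
$$
and the restrictions $\rho, \rho'$ of $\rho_i$ to $J_{i-1}, J_i$. Condition (i) holds because $J_{i-1} J_i F_0 = 0$. It implies $(\ker \rho) F \subset 0 :_{\HH} J_i$. On the other hand, the ideal $\fb := J_{i-1} \cap (w)$ lies in $\ker \rho$, kills $F_1$, and satisfies $\fs + \fb = J_{i-1}$. Hence
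$$
(\ker \rho) F \supset \fb F = \fb F_0 = J_{i-1} F_0 = 0 :_{\HH} J_i .
$$
The same argument applies to $\rho'$, so (ii) holds. Taking $U = \ker \varphi_i$ and $V = \ker \psi_i$, we see that $\Ann F$ links $\fa_{i-1}$ and $\fa_i$.

Since $n$ is even, our choice of the basis of $L$ gives
$$
\fa_0 = u_1 I + (u_i \mid i \neq 1) + (g_0), \qquad \fa_n = u_2 I' + (u_i \mid i \neq 2) + (g_n).
$$
By Lemma \ref{lem-ends} these ideals are evenly G-linked to $I$ and $I'$, respectively. Therefore $I$ and $I'$ are evenly G-linked.
\end{proof}

\begin{remark} \label{rem-cyclic}
The surjectivity answers, for $c \geq 3$, the question at the end of Section 5 of \cite{N2}: every even liaison class contains a cyclic module. The idea of trading a module for a cyclic one at the cost of complete intersections has a predecessor in Smoke's work on Grothendieck groups \cite{Smoke}.
\end{remark}

\begin{remark} \label{rem-codim2}
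For $\cA = \cC$ the hypothesis $c \geq 3$ cannot be dropped. Let $R$ be the coordinate ring of a general complex hypersurface of degree at least three in $\PP^5$, and let $c = 2$. All arithmetically Cohen-Macaulay bundles of rank two on this hypersurface split \cite{MRR}. By the Serre correspondence, every ideal of codimension two with Gorenstein quotient is a complete intersection. So G-links preserve perfection. Take a module $A \in \cC$ of infinite projective dimension, and put $M := A \oplus A^{\dagger}$. Choosing general forms $x_i, y_j$ in $\Ann M$, we get as above a perfect ideal $\fs$ of codimension two and an epimorphism from $\fs$ onto a shift of $M$. Let $\fa$ be its kernel. Then $R/\fa$ and $R/\fs$ are Cohen-Macaulay and have the same class in $\Lambda(\cC)$, so they are evenly linked as modules. But $\fa$ is not perfect, and thus it is not in the G-liaison class of $\fs$.
\end{remark}

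\section{Liaison classes and Chow groups} \label{sec-chow}

The purpose of this section is to compute the group $\Lambda = \Lambda(\cC)$ in geometric terms. Let $R$ be graded, let $X := \Proj R$, and assume $d := \dim X - c \geq 0$. We write $Z_j(X)$ for the group of $j$-cycles and $h$ for the hyperplane class, and we put
$$
\CHb_j(X) := \CH_j(X)/h \cdot \CH_{j+1}(X).
$$

Let $\cG$ be the quotient of $K_0(\cC) = K_0(\widehat{\cC})$ by the relations $[M] = [M(1)]$. Then $\Lambda$ is a quotient of $\cG$, and $\dagger$ induces the involution
$$
[M]^{\dagger} = \sum_{i \geq 0} (-1)^i [\Ext_R^{c+i}(M, \omega)]
$$
of $\cG$. If $\fp$ is the ideal of a closed point of $X$ and $\ell \notin \fp$ is a linear form, then $[R/(\fp, \ell)] = 0$ in $\cG$. So the class of the module $K$ is torsion, and it is zero if $K$ is algebraically closed. Modulo this class, $\cG$ is the Grothendieck group of the category $\Coh_{\leq d}(X)$ of coherent sheaves of dimension at most $d$, modulo the relations $[\cF] = [\cF(1)]$.

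We use the singular Riemann-Roch theorem (\cite{Fulton}, Section 18.3). For a projective scheme $W$ it provides an isomorphism $\tau = \sum \tau_j$ from the rational Grothendieck group of coherent sheaves onto $\CH_*(W)_{\QQ}$. This map commutes with closed embeddings and satisfies
$$
\tau(\cF(1)) = e^h \cdot \tau(\cF), \qquad \tau_j(R\mathcal{H}om(\cF, \omega_W^{\bullet})) = (-1)^j \tau_j(\cF),
$$
where $\omega_W^{\bullet}$ is the dualizing complex (\cite{Fulton}, Example 18.3.19).

\begin{theorem} \label{thm-chow}
The classes $\tau_{d-i}(\widetilde{M})$ with odd $i$ induce an isomorphism
$$
\Lambda \otimes \QQ \; \cong \bigoplus_{1 \leq i \leq d, \; i \text{ odd}} \CHb_{d-i}(X)_{\QQ}.
$$
\end{theorem}

\begin{proof}
Passing to the limit over the closed subschemes $W \subset X$ of dimension at most $d$, we obtain
$$
K_0(\Coh_{\leq d}(X))_{\QQ} \cong Z_d(X)_{\QQ} \oplus \bigoplus_{j < d} \CH_j(X)_{\QQ}.
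$$
The operators $e^h - 1$ and $h$ have the same image. Hence
$$
\cG_{\QQ} \cong Z_d(X)_{\QQ} \oplus \bigoplus_{j < d} \CHb_j(X)_{\QQ}.
$$
If $A \in \cC$ and $\widetilde{A}$ is a sheaf on $W$, then $R\mathcal{H}om(\widetilde{A}, \omega_W^{\bullet})$ is a twist of $\widetilde{A^{\dagger}}[d]$. So $\dagger$ acts on the summand of dimension $d-i$ as multiplication by $(-1)^i$. The classes of linking modules are fixed by $\dagger$, and already those of the modules $A \oplus A^{\dagger}$ span the whole fixed space. The claim follows.
\end{proof}

\begin{example} \label{ex-chow}
(i) If $d = 0$ and $K$ is algebraically closed, then $\Lambda = 0$, because $\cG$ is generated by the coordinate rings of points. So all zero-dimensional subschemes of an arithmetically Cohen-Macaulay variety of dimension at least three are evenly G-linked on it. Similarly, $\Lambda = 0$ if $c = \dim R$, since the residue field is then a linking module. For Gorenstein rings the resulting statement about $\fm$-primary ideals is due to Somasundaram \cite{Som}.

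(ii) On a smooth complex quadric of dimension eight, $\CHb_4(X)$ has rank one. Hence there are infinitely many G-liaison classes of arithmetically Cohen-Macaulay subschemes of codimension three on this quadric.
\end{example}

For curves we can dispense with rational coefficients. Let $d = 1$ and let $K$ be algebraically closed. The localization sequence (\cite{Quillen}, \S 7.5) gives an exact sequence
$$
0 \to \CH_0(X) \to K_0(\Coh_{\leq 1}(X)) \to Z_1(X) \to 0.
$$
Here $[\cF(1)] - [\cF]$ is the product of $h$ and the $1$-cycle of $\cF$. Thus we get an exact sequence
$$
0 \to \CHb_0(X) \to \cG \to Z_1(X) \to 0 .
$$
The involution $\dagger$ is the identity on $Z_1(X)$ and multiplication by $-1$ on $\CHb_0(X)$. So $\xi \mapsto \xi^{\dagger} - \xi$ induces a homomorphism
$$
\kappa: \Lambda \to \CHb_0(X).
$$
By a curve we mean a locally Cohen-Macaulay subscheme of pure dimension one. For a curve $Y \subset X$ we call $\kappa(Y) := \kappa([R/I_Y]) = [\omega_Y] - [\cO_Y]$ its \emph{canonical class}. If $Y$ is smooth, this is the class of a canonical divisor.

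\begin{theorem} \label{thm-curves}
If $d = 1$ and $K$ is algebraically closed, then $\kappa$ is an isomorphism from $\Lambda$ onto the subgroup $2 \cdot \CHb_0(X)$.
\end{theorem}

\begin{proof}
Let $\cL$ be a sheaf of pure dimension one on a complete intersection curve $W \subset X$. If $\cL$ carries a perfect symmetric pairing with values in a twist of $\omega_W$, then $H^0_*(\cL)$ is a symmetric linking module, so $[\cL] = 0$ in $\Lambda$. This applies to $\nu_* \theta$, where $\nu$ is the normalization of an integral curve in $X$ and $\theta$ is a square root of the canonical bundle of the normalization. The cycles of these sheaves generate $Z_1(X)$. Hence the natural map $\iota: \CHb_0(X) \to \Lambda$ is surjective. As $\kappa \iota = -2$, it remains to show that $\iota$ kills the class of every zero-cycle $z$ with $2z = 0$ in $\CHb_0(X)$.

The kernel of $Z_0(X) \to \CHb_0(X)$ is generated by the cycles $\nu_* \dv \sigma$, where $\nu$ is as above and $\sigma$ is a non-zero rational section of $\nu^* \cO(1)$. So $2z = \sum \pm \nu_{i*} \dv \sigma_i$. After adding to $z$ those cycles $\nu_{i*} \dv \sigma_i$ that occur with a minus sign, we may assume
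$$
2z = \sum \nu_{i*} \dv \sigma_i .
$$
Choose square roots $\theta_i$ as above, and divisors $D_i$ such that $\dv \sigma_i + 2D_i$ is effective. Put $D := \sum \nu_{i*} D_i$ and $\cE := \bigoplus \nu_{i*} \theta_i(-D_i)$, and let $W$ contain all the curves involved. The products $(a, b) \mapsto \sigma_i ab$, followed by the trace maps, define a generically perfect symmetric pairing $\cE \times \cE \to \omega_W(1)$. For a coherent sheaf $\cL \supset \cE$ of rational sections of $\cE$, let $\cL^{\#} \cong \mathcal{H}om(\cL, \omega_W(1))$ be the sheaf of rational sections whose products with $\cL$ lie in $\omega_W(1)$. Then $\cE \subset \cE^{\#}$, and the cycle of $\cE^{\#}/\cE$ is $2(z + D)$.

We now use the standard reduction from the theory of quadratic lattices. Choose $\cL$ maximal with $\cE \subset \cL \subset \cL^{\#}$. By duality, $\cL/\cE$ and $\cE^{\#}/\cL^{\#}$ have the same cycle. So each stalk $T$ of $\cL^{\#}/\cL$ has even length. The module $T$ inherits a symmetric pairing with values in the injective hull of the residue field. By maximality it has no non-zero totally isotropic submodule. The maximal ideal $\mathfrak n$ of the point kills $T$, for otherwise the last non-zero module $\mathfrak n^k T$ would be totally isotropic. Thus $T$ is a $K$-vector space without isotropic vectors. As $K$ is algebraically closed, its dimension is at most one, hence zero.

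Therefore $\cL = \cL^{\#}$, and $\cL/\cE$ has the cycle $z + D$. In $\Lambda$ we get
$$
0 = [\cL] = [\cE] + \iota(z + D) = \sum [\nu_{i*} \theta_i] + \iota(z) = \iota(z),
$$
as desired.
\end{proof}

For a curve $Y$, the complex $D(R/I_Y)$ has only one cohomology module, the dual of the Rao module $H^1_{\fm}(R/I_Y)$. So Theorem \ref{thm-main} takes the following form.

\begin{corollary} \label{cor-curves}
Let $X$ be an arithmetically Cohen-Macaulay variety of dimension at least four over an algebraically closed field. Two curves $Y, Y' \subset X$ are evenly G-linked on $X$ if and only if their Rao modules are isomorphic up to shift and $\kappa(Y) = \kappa(Y')$ in $\CH_0(X)/h \cdot \CH_1(X)$. Every pair consisting of a graded $R$-module of finite length, up to shift, and an element of $2 \cdot \CHb_0(X)$ comes from a curve.
\end{corollary}

\begin{corollary} \label{cor-fano}
Let $X \subset \PP^{n+1}$ be a smooth complex hypersurface of degree $e$, where $n \geq 4$.
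\begin{itemize}
\item[(a)] If $e \leq n+1$, then two curves are evenly G-linked on $X$ if and only if their Rao modules are isomorphic up to shift. In particular, all arithmetically Cohen-Macaulay curves are glicci on $X$.
\item[(b)] If $e \geq n+2$, then, for each graded $R$-module of finite length, the curves that have a shift of it as Rao module form uncountably many even G-liaison classes on $X$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The Fano hypersurface $X$ is rationally chain connected and contains a line (\cite{Kollar}, Chapter V). Hence $\CH_0(X) \cong \ZZ$ and $\CHb_0(X) = 0$.

(b) Now $X$ has a non-zero holomorphic $n$-form. By the theorem of Mumford and Roitman, the points of $X$ do not all have the same class in $\CH_0(X)_{\QQ}$. The points with a given class form a countable union of closed subsets, which must be proper (for both facts see \cite{Voisin}, Chapter 10). So $\CH_0(X)_{\QQ}$ is uncountable. If we push a $1$-cycle $Y$ forward to $\PP^{n+1}$ and restrict it to $X$, we get $e \, h \cdot Y = (\deg Y) h^n$. Thus $h \cdot \CH_1(X)_{\QQ}$ has dimension one, and $2 \cdot \CHb_0(X)$ is uncountable.
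\end{proof}

\section{Liaison of perfect modules} \label{sec-perfect}

In this section we decide the injectivity problem of \cite{N2} by means of Corollary \ref{cor-injective}. Recall that $\Lambda'(\cP)$ is a quotient of $\Lambda(\cP)$. We begin with the positive result. For perfect modules of codimension one it is due to Nagel (\cite{N2}, Theorem 7.1).

\begin{theorem} \label{thm-regular}
Let $R$ be a polynomial ring over $K$ or a regular local ring containing a field. Then $\Lambda(\cP) = 0$ for every $c$. Hence $\Phi$ and $\Psi$ are injective, and every perfect module of codimension $c$ is in the liaison class of a complete intersection.
\end{theorem}

\begin{proof}
It suffices to show that $K_0(\cP)$, modulo shifts, is generated by complete intersections. In the local case this is a known consequence of Gersten's conjecture. We give an argument that covers both cases. Let $\cG_j$ be the Grothendieck group of modules of codimension at least $j$, modulo shifts. We use two facts.
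\begin{itemize}
\item[(i)] Modules of codimension greater than $j$ have class zero in $\cG_j$. So $\cG_j$ is the group of cycles of codimension $j$.
\item[(ii)] If $j \geq 1$, this group is generated by the cycles of the modules $R/(\fp, g)$, where $\fp$ is a prime of height $j-1$ and $g \in \fm \setminus \fp$.
\end{itemize}
In the local case both are part of Gersten's conjecture, which was proved by Quillen \cite{Quillen} and Panin \cite{Panin}. In the graded case, (ii) holds because the Chow groups of projective space are generated by linear subspaces. For (i), let $N$ have codimension greater than $j$. After a linear change of coordinates we have $R = R'[x]$, where $N$ is finite over $R'$. Then $N' := R \otimes_{R'} N$ has codimension at least $j$, and $x \otimes 1 - 1 \otimes x$ gives an exact sequence $0 \to N'(-1) \to N' \to N \to 0$.

Now we use induction on $j$, the case $j = 0$ being clear. Let $\fp, g$ be as in (ii), and write $[R/\fp] = \sum n_i [R/\fc_i]$ with complete intersections $\fc_i$ of codimension $j-1$. If $g$ is regular modulo all the $\fc_i$, then $[R/(\fp, g)] = \sum n_i [R/(\fc_i, g)]$ as cycles (\cite{Fulton}, Lemma A.2.7). In the local case we can arrange this by changing $g$ modulo $\fp$. In the graded case we can arrange it for a general linear form $\ell$ and, after a change modulo $\fp$, for $\ell^k g$ with $k \gg 0$. This suffices because $[R/(\fp, g)] = [R/(\fp, \ell^k g)] - k [R/(\fp, \ell)]$.
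\end{proof}

Since $\cP = \cC$ over a regular ring, the deficiency is the only invariant left in Theorem \ref{thm-main} for these rings. A single quadratic equation changes the picture.

\begin{theorem} \label{thm-quadric}
Let $S := K[x,y,z,w]/(xy - zw)$ and $c = 3$.
\begin{itemize}
\item[(a)] If $R$ is the localization of $S$ at the vertex, then $\Lambda'(\cP)$ maps onto $\ZZ$.
\item[(b)] If $R$ is the graded ring $S$, then $\Lambda'(\cP)$ maps onto $K^*/\{\pm 1\}$.
\end{itemize}
In both cases the perfect modules of codimension three form infinitely many liaison classes, and $\Phi$ and $\Psi$ are not injective.
\end{theorem}

\begin{proof}
(a) Put $\fp := (x, z)$. The intersection multiplicity
$$
\chi(A) := \sum (-1)^i \length \Tor_i^R(A, R/\fp)
$$
is additive on $\cP$. Dutta, Hochster, and McLaughlin \cite{DHM} constructed a module $A \in \cP$ with $\chi(A) = -1$. Since $R/\fp$ is Gorenstein of codimension one, for all $A \in \cP$ we have
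$$
\RHom_R(A \otimes^{L}_R R/\fp, R) \cong A^{\dagger}[-3] \otimes^L_R (R/\fp)[-1].
$$
As $\dim R = 3$, the Euler characteristic of the left-hand side is $-\chi(A)$. That of the right-hand side is $\chi(A^{\dagger})$. So $\chi$ vanishes on all linking modules.

(b) Let $X = \Proj R \cong \PP^1 \times \PP^1$, and let $\cT$ be the category of perfect complexes of graded modules with cohomology of finite length. Thomason's localization theorem \cite{TT}, in its equivariant form \cite{KR}, yields an exact sequence
$$
K^* \otimes \ZZ[t^{\pm 1}] \to K^* \otimes K_0(X) \stackrel{\partial}{\longrightarrow} K_0(\cT) \to \ZZ[t^{\pm 1}] \to K_0(X),
$$
in which $t$ is mapped to $[\cO_X(1)]$. Here we have used that the $i$-th $K$-group of graded free $R$-modules is $K_i(K) \otimes \ZZ[t^{\pm 1}]$, and that $K_1(X) = K^* \otimes K_0(X)$ by the projective bundle formula \cite{Quillen}. The kernel of the last map is the ideal generated by $(1-t)^3$. It follows that $K_0(\cT)$ is the direct sum of the image of $\partial$ and the free abelian group on the shifts of $B := R/(\ell_1, \ell_2, \ell_3)$, where the $\ell_i$ are a linear system of parameters.

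Define $\varepsilon: K_0(X) \to \ZZ$ by $\varepsilon(\cE) = a - b$ if $\det \cE = \cO(a,b)$. This map is surjective, invariant under twisting by $\cO_X(1)$, and zero on the sheaves $\cO_X(j)$. So there is a shift invariant epimorphism
$$
\chi: K_0(\cT) \to K^*, \qquad \partial(\lambda \otimes [\cE]) \mapsto \lambda^{\varepsilon(\cE)}, \qquad [B(j)] \mapsto 1 .
$$
The duality $\RHom_R(-, R)$ acts on the exact sequence above. It sends $\lambda \otimes [\cE]$ to $\lambda^{-1} \otimes [\cE^*]$ and $[B]$ to $-[B(3)]$. Since $\varepsilon(\cE^*) = -\varepsilon(\cE)$, it preserves $\chi$. On the other hand, up to shift it sends the class of $A \in \cP$ to $-[A^{\dagger}]$. Hence $\chi(A^{\dagger}) = \chi(A)^{-1}$, and $\chi(C) = \pm 1$ for every linking module $C$.

It remains to note that $K_0(\cP) \to K_0(\cT)$ is surjective. If $Q \in \cT$, then $Q[-2j] \in \cN$ for large $j$. Lemma \ref{lem-killing} gives a morphism from $Q[-2j]$ to a module in $\cP$ whose cone is built from modules in $\cP$. This completes the proof.
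\end{proof}

\begin{remark} \label{rem-final}
(i) By Theorem \ref{thm-main}, each of the classes in Theorem \ref{thm-quadric} contains a module $R/I$. So the perfect $\fm$-primary ideals of the quadric cone form infinitely many classes under links by perfect Gorenstein ideals. They form a single class once imperfect ideals with Gorenstein quotient are admitted (Example \ref{ex-chow}(i)).

(ii) The same ring shows that $\Phi$ need not be surjective, contrary to the expectation in \cite{N2}, Remark 5.11. The ideal $(x,z)$ is a maximal Cohen-Macaulay module that is locally free away from the vertex. So it represents an element of the target of $\Phi$ for $c = 2, 3$. Its divisor class is non-zero, whereas all syzygies of a module of codimension at least two have trivial determinant.
\end{remark}

\end{document}
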